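\documentclass[leqno,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
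\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}

\title{The structure of the blow-up locus of Fueter sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the blow-up locus of a bounded energy sequence of Fueter sections of a bundle of compact hyperk\"ahler manifolds over a $3$--manifold is contained in finitely many Lipschitz arcs.
For Fueter maps we show that it is a locally finite balanced graph wherever the limit is smooth.
Conversely, every closed subset of a coordinate circle in $T^3$ is the blow-up locus of a sequence of Fueter maps with a Hamiltonian perturbation.
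Thus non-removable singularities do form, they can fill a Cantor set of dimension one, and the bubbling locus can be a segment or a Cantor set.
This disproves the conjectures which Walpuski made alongside his compactness theorem.
\end{abstract}

\section{Introduction}

Let $M$ be a closed oriented Riemannian $3$--manifold and $\fX\to M$ a bundle of compact hyperk\"ahler manifolds with a connection.
Let $I$ identify the unit sphere of each $T_xM$ isometrically with the sphere of complex structures of $\fX_x$, and let $\fp$ be a smooth vertical vector field on $\fX$.
We study sequences of smooth sections $u_i$ satisfying the perturbed \textbf{Fueter equation} and an energy bound:
\begin{equation}
  \label{Eq_Fueter}
  \fF u_i:=\sum_{a=1}^3 I(v_a)\nabla_{v_a}u_i=\fp\circ u_i
  \quad\text{and}\quad
  \int_M|\nabla u_i|^2\leq c_\cE .
\end{equation}
Here $(v_1,v_2,v_3)$ is a local orthonormal frame.
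If $\fX=M\times X$ for a fixed hyperk\"ahler manifold $(X,I_1,I_2,I_3)$, then $I$ amounts to a global frame with $I(v_a)=I_a$, and we speak of \textbf{Fueter maps}.
The Floer theory of Hohloch, Noetzel, and Salamon \cite{HNS09} concerns the case in which $\fp$ is the gradient along $X$ of a Hamiltonian $H\in C^\infty(M\times X)$.
The basic compactness result is the following.

\begin{theorem}[{Walpuski \cite[Theorem 1.9]{Wal17}}]
  \label{Thm_W}
  A subsequence of $(u_i)$ converges in $C^\infty_{\rm loc}$ to a solution $u$ outside a closed set $S$ with $\cH^1(S)<\infty$.
  The measures $\mu_i:=|\nabla u_i|^2\cH^3$ converge weakly to $\mu=|\nabla u|^2\cH^3+\nu$, and $\nu=\Theta\,\cH^1\lfloor S$ is rectifiable.
  Moreover, $S=\Gamma\cup\sing(u)$ with
  \[
    \Gamma:=\supp\nu
    \quad\text{and}\quad
    \sing(u):=\Big\{x\in M:\limsup_{r\downarrow0}\frac1r\int_{B_r(x)}|\nabla u|^2>0\Big\},
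  \]
  and $\cH^1(\sing(u))=0$.
\end{theorem}

We take $S$ as small as possible and call it the \textbf{blow-up locus}; $\Gamma$ is the \textbf{bubbling locus}.
Walpuski \cite[Section 1]{Wal17} conjectured that:
\begin{itemize}
\item $u$ extends to $M\setminus\sing(u)$, and $\sing(u)$ is finite, or at worst countable and closed;
\item $\Gamma$ is a graph with at most countably many vertices, $\Theta$ is constant on its edges, and its vertices are balanced.
\end{itemize}
Since then, Bellettini and Tian \cite[Theorem 1.2 and Section 7]{BT19} have proved that $\Theta$ is almost everywhere a sum of energies of holomorphic spheres.
For triholomorphic maps they also proved that the blow-up locus is smooth, with constant density, in any ball in which $u$ is smooth and in which the locus is \emph{assumed} to lie in one Lipschitz graph \cite[Theorem 1.3]{BT19}; see also \cite{LZ23}.
Rzemieniecki \cite{Rze26} showed that bubbling has infinite codimension, provided $u$ is smooth and the bubbles attach to it.
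Esfahani \cite{Esf23} excluded singularities in a setting without holomorphic spheres.
To our knowledge, nothing beyond rectifiability and finite length was known about the shape of $S$ in general, and there was no example with $\sing(u)\neq\varnothing$.

Our first result needs no further hypothesis.

\begin{theorem}
  \label{Thm_A}
  In the situation of Theorem~\ref{Thm_W}, $S$ is contained in finitely many Lipschitz arcs.
  More precisely, there is an $N\in\N$, and for each $x\in M$ a finite set $\fd_x\subset T_xM$ of unit vectors, depending only on $c_\cE$ and the data in \eqref{Eq_Fueter}, such that:
  \begin{itemize}
  \item
    For every $x\in S$ and $\kappa>0$ there is a $\delta>0$ such that $S\cap B_\delta(x)$ is covered by at most $N\cdot\#\fd_x$ arcs
    \[
      [0,\delta]\ni t\mapsto\exp_x(tv+\phi(t)),
    \]
    where $v\in\fd_x$ and $\phi\colon[0,\delta]\to v^\perp$ is $\kappa$--Lipschitz with $\phi(0)=0$.
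  \item
    For $\nu$--almost every $x$ the line $T_x\Gamma$ is spanned by an element of $\fd_x$.
  \end{itemize}
\end{theorem}

The second bullet was proved in \cite{Wal17} for simple fibres with $b_2\geq6$.
Our second result confirms the conjecture on $\Gamma$ for Fueter maps, away from the singularities of the limit.
For $\xi\in S^2$ we write $v_\xi:=\sum\xi_av_a$.

\begin{theorem}
  \label{Thm_B}
  Suppose that $\fX=M\times X$.
  Let $M_{\rm reg}$ be the open set of points near which $u$ extends smoothly.
  Then $S\cap M_{\rm reg}=\Gamma\cap M_{\rm reg}$ is a locally finite embedded graph in $M_{\rm reg}$.
  Its edges are integral curves of finitely many of the vector fields $v_\xi$, and $\nu$ has constant density $\Theta_e$ on each edge $e$.
  At each vertex the outgoing unit tangents $v_e$ satisfy $\sum_e\Theta_ev_e=0$.
\end{theorem}

For a parallel frame and $\fp=0$, such a graph structure follows from Allard and Almgren \cite{AA76}, as is pointed out in \cite{Wal17}.
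Our third result shows that the word ``contained'' in Theorem~\ref{Thm_A} and the restriction to $M_{\rm reg}$ in Theorem~\ref{Thm_B} are both unavoidable.

\begin{theorem}
  \label{Thm_C}
  Let $X$ be a hyperk\"ahler $K3$ surface such that $(X,-I_1)$ contains a smooth rational curve, of area $E/2$, say.
  Let $M=S^1\times T^2=(\R/2\pi\Z)^3$ with its standard frame, and let $K\subset S^1$ be any closed set.
  There are Hamiltonians $H_i\to H$ in $C^\infty(M\times X)$, which can be taken arbitrarily $C^\infty$--small, and smooth maps $u_i\colon M\to X$ of bounded energy with $\fF u_i=\nabla H_i(u_i)$, such that:
  \begin{itemize}
  \item $S=K\times\{0\}$ and $\nu=E\,\cH^1\lfloor S$.
  \item $\sing(u)$ consists of those $(t,0)\in S$ for which $t$ is not a Lebesgue density point of $K$.
  \item $u$ does not extend continuously to any point of $\del K\times\{0\}$.
  \end{itemize}
  If $X$ is replaced by $X\times T^4$, then the same holds with $H_i=H$ for all $i$.
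\end{theorem}

The last sentence places the examples within the exact hypotheses of Theorem~\ref{Thm_W}.
Both conjectures therefore fail:
\begin{itemize}
\item If $K$ is a null Cantor set of dimension one, then no energy is lost, and $\sing(u)=S$ has Hausdorff dimension one.
\item If $K$ is an interval, then $\Gamma$ is a segment with two free, hence unbalanced, ends.
\item If $K$ is a Cantor set all of whose non-empty open subsets have positive measure, then $\Gamma=S$ is totally disconnected and $u$ is discontinuous at each of its points. So $u$ does not extend to $M\setminus\sing(u)$, and $\sing(u)$ is not closed.
\end{itemize}
In particular, $\sing(u)$ has to be distinguished from the closed singular set used in \cite{BT19}.

\begin{remark}
  If $K$ is a point, then $u$ has an isolated singularity.
  Its rescalings converge to a constant off a line and their energy concentrates on that line.
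  Rzemieniecki \cite[Section 1]{Rze26} asks whether such ``pure bubbling'' singularities exist; for Hamiltonian-perturbed maps they do.
\end{remark}

\begin{remark}
  The perturbation in Theorem~\ref{Thm_C} can be moved into the connection, by setting $\nabla_tu:=\del_tu+I_1\nabla H(u)$.
  However, the construction relies on flat functions.
  We do not decide the conjectures for real analytic data, nor for $\fp=0$ with the product connection.
\end{remark}

\begin{remark}
  The blow-up analysis below builds on Lin \cite{Lin99}, and homology classes of slices are also used in \cite{BT19}.
  The main new ingredient is a Liouville theorem, which is proved by comparing height and tilt in the manner of Allard \cite{All72}.
  Prescribing a singular set by absorbing a flat error into the data is an idea of Simon \cite{Sim23} for minimal hypersurfaces.
  The closest relative of Theorem~\ref{Thm_C} is due to Jiang, Li, and Yu \cite{JLY26}, who construct stationary harmonic maps with singular sets of codimension two.
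  Singularities of harmonic maps with constant tangent maps go back to Hardt, Lin, and Poon \cite{HLP92}.
\end{remark}

\paragraph{Conventions}
Up to the end of Section~\ref{Sec_Graph} we are in the situation of Theorem~\ref{Thm_W}.
We orient $M$ so that $I(v_1)I(v_2)=I(v_3)$ for positive frames, and set $\omega_a:=\inner{I_a\,\cdot}{\cdot}$.
The notation $x\lesssim y$ means $x\leq cy$ for a constant $c$.
We fix a smooth non-increasing function $\psi$ with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$.
Subsequences are not relabelled.

\section{Blow-up limits}

We use two estimates from \cite[Propositions 2.1 and 3.1]{Wal17}.
There are $c,r_0,\epsilon_0>0$ such that, for all $i$, all $x\in M$ and $0<s\leq r\leq r_0$,
\begin{gather}
  \label{Eq_Mono}
  e^{cs}s^{-1}\mu_i(B_s(x))\leq e^{cr}r^{-1}\mu_i(B_r(x))+cr^2,\\
  \label{Eq_Eps}
  \mu_i(B_r(x))\leq\epsilon_0r
  \quad\Longrightarrow\quad
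  \sup_{B_{r/4}(x)}|\nabla u_i|^2\lesssim r^{-3}\mu_i(B_r(x))+1.
\end{gather}
Elliptic estimates then bound the higher derivatives.
It follows that $\mu_i(B_r(x))\leq2\Lambda r$ for a constant $\Lambda$, and that $\lim_{r\downarrow0}\mu(B_r(x))/2r$ exists everywhere and is at least $\epsilon_0/2$ on $S$.
Set $\epsilon_1:=\epsilon_0/8$.

Fix $x_0\in M$ and set $X:=\fX_{x_0}$.
Choose normal coordinates centred at $x_0$ and trivialise $\fX$ near $x_0$.
Write $I_a$ for the complex structure on $X$ corresponding to the coordinate vector $e_a$.

\begin{definition}
  Let $i_k\in\N$, $x_k\to0$ and $r_k\to0$, and set $U_k(y):=u_{i_k}(x_k+r_ky)$.
  If the Gram matrices $\inner{\del_aU_k}{\del_bU_k}\,\cH^3$ converge weakly to a matrix $G$ of Radon measures on $\R^3$, then $G$ is called the \textbf{model} of $(i_k,x_k,r_k)$.
  We set
  \[
    \gamma:=\operatorname{tr}G,\qquad
    T:=\gamma\mathbf 1-2G,\qquad
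    \theta_G(y,r):=\frac{\gamma(B_r(y))}{2r}.
  \]
\end{definition}

Every such sequence has a model after passing to a subsequence, and $G$ is positive semi-definite.
When several sequences are compared, they have the same $i_k$, which we then omit.
The connection, $\fp$ and the dependence of the data on the base point disappear under rescaling.
In particular, $|\sum I_a\del_aU_k|\leq o(1)(|\rd U_k|+1)$ locally uniformly, and $\theta_G\leq\Lambda$.
By \eqref{Eq_Eps}, if $\theta_G(y,r)\leq\epsilon_1$, then on $B_{r/10}(y)$ the $U_k$ subconverge smoothly to a solution $U$ of $\sum I_a\del_aU=0$, whose Gram matrix is $G$, and
\begin{equation}
  \label{Eq_ModelEps}
  |\rd U|^2\lesssim r^{-2}\theta_G(y,r).
\end{equation}

\begin{prop}
  \label{Prop_Stress}
  $T_{ab}$ is the weak limit of $-2\,U_k^*\omega_a(e_{b+1},e_{b+2})$, with indices taken modulo $3$.
  In particular, $\operatorname{div}T=0$.
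\end{prop}

\begin{proof}
  Suppose that $\sum I_aL_a=0$, that is, $L_3=I_2L_1-I_1L_2$.
  Taking the norm of this equation, and pairing it with $I_1L_1$ and with $I_2L_2$, gives
  \[
    |L_3|^2=|L_1|^2+|L_2|^2+2\omega_3(L_1,L_2),\qquad
    \omega_1(L_3,L_1)=\omega_2(L_2,L_3)=\inner{L_1}{L_2}.
  \]
  Together with their cyclic permutations, these say that $-2\omega_a(L_{b+1},L_{b+2})=|L|^2\delta_{ab}-2\inner{L_a}{L_b}$.
  For arbitrary $L$ this therefore holds up to $O(|L|\,|\sum I_aL_a|)$.
  Apply this to $\rd U_k$ and use $\rd U_k^*\omega_a=0$.
\end{proof}

Testing $\operatorname{div}T=0$ with radial vector fields gives the monotonicity formula
\[
  \theta_G(0,R)-\theta_G(0,r)=\int_{B_R\setminus B_r}|y|^{-3}G(y,y),
\]
and likewise at every centre.
Hence $\theta_G(y):=\lim_{r\downarrow0}\theta_G(y,r)$ exists.
By \eqref{Eq_Mono}, if $G$ and $G'$ are the models of $(x_k,R_k)$ and $(x_k,r_k)$ with $r_k=o(R_k)$, then
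\begin{equation}
  \label{Eq_Compare}
  \theta_{G'}(y,r)\leq\theta_G(0)\quad\text{for all $y$ and $r$}.
\end{equation}

We call $G$ a \textbf{cone} if $\theta_G(0,\cdot)$ is constant; then $G(y,y)=0$.
We call $G$ \textbf{$v$--invariant}, for a unit vector $v$, if $G(v,v)=0$.
In this case $Gv=0$, so $Tv=\gamma v$ and $\del_v\gamma=0$.
Writing $y=(t,w)\in\R v\oplus v^\perp$, we have $\gamma=\rd t\otimes m$ for a measure $m$ on $v^\perp$, and $\theta_G(0,R)=\int(1-|w|^2/R^2)_+^{1/2}\,\rd m$.
Thus
\begin{equation}
  \label{Eq_m}
  \theta_G(0)=m(\{0\})\quad\text{and}\quad\lim_{R\to\infty}\theta_G(0,R)=m(v^\perp).
\end{equation}
For a $v$--invariant cone, $m=\Theta\delta_0$ with $\Theta\geq0$.
We call it a \textbf{line} of direction $v$ and density $\Theta$.

A \textbf{tangent model} of $G$ at $y$ is a limit of rescalings of $G$ about $y$, at scales tending to zero.
It is a cone of density $\theta_G(y)$.
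It is a line of direction $v$ if $G$ is $v$--invariant, and also if $G$ is a cone and $y=v$.
If $G$ is the model of $(x_k,R_k)$, then, by a diagonal argument, each tangent model at $y$ is the model of $(x_k+R_ky,\rho_kR_k)$ along a subsequence, for some $\rho_k\to0$.
Given any null-sequence $(\delta_k)$, we can arrange that $\delta_k=o(\rho_k)$.

\section{Quantisation of the flux}

Fix a unit vector $v$ and rotate the coordinates so that $v=e_1$.
Write $y=(t,w)$ with $w=(y_2,y_3)$, and set $\psi_R:=\psi(|w|/R)$,
\[
  Q_R:=\{|t|<R,\ |w|<R\},\qquad
  \Sigma_R:=\{|t|\leq R,\ R/2\leq|w|\leq R\}.
\]
The \textbf{height} of $G$ is
\[
  h_G(R):=R^{-3}\int_{Q_R}|w|^2\,\rd\gamma .
\]
If $\eta_0>0$ is sufficiently small and $h_G(2R)\leq\eta_0$, then \eqref{Eq_ModelEps} applies along $\Sigma_R$ and gives
\begin{equation}
  \label{Eq_Shell}
  R^2\sup_{\Sigma_R}|\rd U|^2\lesssim h_G(2R).
\end{equation}
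We fix $\eta_0$ so small that, for $k\gg1$, $U_k$ maps each circle $\{t\}\times\del D_\rho\subset\Sigma_R$ to a loop much shorter than the convexity radius of $X$.
Filling this loop with a geodesic cone closes $U_k|_{\{t\}\times D_\rho}$ up to a sphere.
Its class $\beta_k\in H_2(X,\Z)/\text{torsion}$ is locally constant in $(t,\rho)$, hence independent of $(t,\rho)$.

\begin{prop}
  \label{Prop_Flux}
  For $k\gg1$ the class $\beta_k$ lies in a finite set $\cB$ depending only on $X$ and $\Lambda$.
  Pass to a subsequence with $\beta_k=\beta$.
  Then, for $\chi\in C_c(-R,R)$ and $a=1,2,3$,
  \[
    \Big|\int\chi(t)\psi_R\,\rd T_{a1}+2\inner{\omega_a}{\beta}\int\chi\,\rd t\Big|
    \lesssim\|\chi\|_{L^1}R^2\sup_{\Sigma_R}|\rd U|^2 .
  \]
\end{prop}

\begin{proof}
  The area of the filling is at most a constant times the squared length of the loop.
  So, for every closed $2$--form $\alpha$ on $X$,
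  \[
    \Big|\inner{\alpha}{\beta_k}-\int_{\{t\}\times D_\rho}U_k^*\alpha\Big|
    \lesssim\|\alpha\|_{L^\infty}R^2\sup_{\Sigma_R}|\rd U_k|^2 .
  \]
  Averaging over $t$ gives $|\inner{\alpha}{\beta_k}|\lesssim(\Lambda+1)\|\alpha\|_{L^\infty}$, which confines $\beta_k$ to a finite set.
  Now take $\alpha=\omega_a$, integrate against $-\chi(t)\,\del_\rho\psi(\rho/R)\,\rd t\,\rd\rho$, and use Proposition~\ref{Prop_Stress}.
\end{proof}

We call $\Phi:=-2\inner{\omega_1}{\beta}$ the \textbf{flux}.
It does not change as $R$ varies in an interval on which $h_G(2R)\leq\eta_0$.
For a line we have $h_G=0$ and $Tv=\gamma v$, which proves the following.

\begin{cor}
  \label{Cor_Lines}
  A line of direction $v$ and density $\Theta$ satisfies $\Theta v=-2\sum_a\inner{\omega_a}{\beta}e_a$ with $\beta\in\cB$.
  In particular, its flux is $\Theta$, and lines have only finitely many possible densities. \qed
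\end{cor}

Let $\fd_{x_0}$ be the finite set of all $\pm b/|b|$ with $b=\sum_a\inner{\omega_a}{\beta}e_a\neq0$ and $\beta\in\cB$.
It contains the direction of every non-zero line.

\section{A Liouville theorem}

A model which stays close to a line at all large scales is translation invariant, provided that its density does not exceed its flux.

\begin{prop}
  \label{Prop_Liouville}
  Given $v$, there is an $\eta\in(0,\eta_0]$ with the following property.
  If a model $G$ satisfies $h_G(R)\leq\eta$ for all $R\geq1$, and its flux $\Phi$ at these scales satisfies $\theta_G(0,R)\leq\Phi$ for all $R>0$, then $G$ is $v$--invariant.
\end{prop}

\begin{proof}
  We proceed in five steps.
  Throughout, $G(e_1,w):=y_2G_{12}+y_3G_{13}$.

  \step1{Reduction to a decay estimate.}

  Let $\chi\in C_c^\infty(-R,R)$.
  Test $\operatorname{div}T=0$ with the vector fields $\chi(t)\psi_R\cdot(0,w)$ and $\chi(t)\psi_R|w|^2e_1$.
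  Since $T_{22}+T_{33}=2G_{11}$, we obtain
  \begin{align}
    \label{Eq_Test1}
    \int\chi\psi_R\,G_{11}&=\int\chi'\psi_R\,G(e_1,w)+O\big(\|\chi\|_{L^\infty}\gamma(\Sigma_R\cap Q_R)\big),\\
    \label{Eq_Test2}
    \int\chi'\psi_R|w|^2(\gamma-2G_{11})&=4\int\chi\psi_R\,G(e_1,w)+O\big(\|\chi\|_{L^\infty}R\,\gamma(\Sigma_R\cap Q_R)\big).
  \end{align}
  Use \eqref{Eq_Test1} at radius $2R$, with $\chi$ the square of a cut-off function.
  The Cauchy--Schwarz inequality gives
  \begin{equation}
    \label{Eq_Cacc}
    G_{11}(Q_R)\lesssim R\,h_G(2R).
  \end{equation}
  Set $\bar h(R):=\sup_{R'\geq R}h_G(R')$.
  It suffices to prove that $\bar h(2R)\leq2^{-3/2}\bar h(R)$ for all $R\geq1$, because then $G_{11}(Q_R)\lesssim R^{-1/2}\to0$ as $R\to\infty$.

  If this fails for some $R$, then $h_G(R')>2^{-3/2}\bar h(R)$ for some $R'\geq2R$, and we rescale so that $R'=1$.
  Thus, if no $\eta$ works, there are models $G_j$, with fluxes $\Phi_j\geq\theta_{G_j}(0,\cdot)$, such that
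  \begin{equation}
    \label{Eq_Contra}
    0<\epsilon_j:=h_{G_j}(1)\to0
    \quad\text{and}\quad
    h_{G_j}(R)\leq2^{3/2}\epsilon_j\quad\text{for all }R\geq\tfrac12 .
  \end{equation}

  \step2{Off the axis $\{w=0\}$, the density of $\epsilon_j^{-1}\gamma_j$ tends to zero locally uniformly.}

  By \eqref{Eq_ModelEps} and \eqref{Eq_Contra}, on each compact set disjoint from the axis and for $j\gg1$, $G_j$ is the Gram matrix of a Fueter map $V_j$ with $|\rd V_j|^2\lesssim\epsilon_j$.
  Let $p_j$ be the value of $V_j$ at a fixed point; we can assume $p_j\to p$.
  By elliptic estimates, $\epsilon_j^{-1/2}\exp_{p_j}^{-1}V_j$ subconverges in $C^\infty_{\rm loc}$ off the axis to a $T_pX$--valued solution $L$ of the linear equation $\sum I_a\del_aL=0$.
  For $R\geq1$, \eqref{Eq_Contra} and \eqref{Eq_Shell} give
  \[
    \int_{Q_R}|w|^2|\rd L|^2\lesssim R^3
    \quad\text{and}\quad
    \sup_{\Sigma_R}|\rd L|\lesssim R^{-1}.
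  \]
  Let $c_R$ be a value of $L$ on $\Sigma_R$.
  Hardy's inequality $\int_0^Rg^2\rho\,\rd\rho\leq R^2g(R)^2+\int_0^R(g')^2\rho^3\,\rd\rho$, applied in the variable $\rho=|w|$, yields
  \[
    \int_{Q_R}|L-c_R|^2\lesssim R^3 .
  \]
  In particular, $L\in L^2_{\rm loc}(\R^3)$.
  As $\|\rd\psi_\delta\|_{L^2(Q_R)}$ is bounded independently of $\delta$, we have $\int_{Q_R}|L||\rd\psi_\delta|\to0$ for $\delta\to0$.
  So $L$ solves the linear equation weakly across the axis, and is harmonic on $\R^3$.
  The interior estimate gives $|\rd L|\lesssim R^{-1}$ on $Q_{R/2}$ for all $R\geq1$.
  Hence $\rd L=0$, which proves the assertion.

  \step3{The measures $\epsilon_j^{-1}|w|^2\gamma_j$ subconverge to a measure $F(t)\,\rd t$ on the axis, and $F^{3/4}$ is convex.}

  By \eqref{Eq_Cacc} and \eqref{Eq_Contra}, the measures
  \[
    \epsilon_j^{-1}|w|^2\gamma_j,\qquad
    \epsilon_j^{-1}G_j(e_1,w),\qquad
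    \epsilon_j^{-1}(G_j)_{11}
  \]
  are locally bounded.
  They subconverge to measures $A$, $B$, $C$, which are supported on the axis by Step 2.
  Step 2 also shows that the error terms in \eqref{Eq_Test1} and \eqref{Eq_Test2} are $o(\epsilon_j)$.
  As $|w|^2C=0$, these identities become $B'=-C$ and $A'=-4B$.
  Therefore $A=F\,\rd t$ for a convex function $F\geq0$ with $F''=4C$.

  Since $G_j$ is positive semi-definite, $(\int\chi\,\rd B)^2\leq\int\chi\,\rd A\int\chi\,\rd C$ for all $\chi\geq0$.
  Taking translates of a mollifier for $\chi$, we see that the mollifications of $F$ satisfy $(F_\delta')^2\leq4F_\delta F_\delta''$.
  Hence $(F_\delta+\delta)^{3/4}$ is convex, and so is $F^{3/4}$.

  \step4{$F$ grows at most linearly.}

  Let $\phi\colon[0,\infty)\to[0,\infty)$ be smooth, non-increasing and compactly supported.
  Choose $R\geq1$ so that $\phi(|y|^2)$ is supported in $B_{R/2}$.
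  The density bound implies
  \[
    \int\phi(|y|^2)\,\rd\gamma_j\leq\Phi_j\int_\R\phi(t^2)\,\rd t .
  \]
  On the other hand,
  $\phi(|y|^2)=\psi_R\cdot\big(\phi(t^2)+\phi'(t^2)|w|^2+O(|w|^4)\big)$ on $Q_R$, and $\gamma_j=(T_j)_{11}+2(G_j)_{11}$.
  By Proposition~\ref{Prop_Flux} and Step 2, $(T_j)_{11}$ contributes $\Phi_j\int\phi(t^2)\,\rd t+o(\epsilon_j)$ to the integral of $\psi_R\phi(t^2)$.
  The term $O(|w|^4)$ contributes $o(\epsilon_j)$, because $|w|^2A=0$.
  Dividing by $\epsilon_j$ and passing to the limit gives
  \[
    0\geq2\int\phi(t^2)\,\rd C+\int\phi'(t^2)F\,\rd t=\int\phi'(t^2)(F-tF')\,\rd t .
  \]
  Here $-\phi'$ can be any non-negative test function on $(0,\infty)$.
  So $\tilde F(t):=F(t)+F(-t)$ satisfies $t\tilde F'\leq\tilde F$ for almost every $t>0$; that is, $\tilde F(t)/t$ is non-increasing.

  \step5{We derive a contradiction.}

  The convex function $F^{3/4}$ grows sublinearly, so $F$ is constant.
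  Hence $h_{G_j}(R)/\epsilon_j\to2FR^{-2}$ for each $R>0$.
  Taking $R=1$ gives $2F=1$.
  Then $h_{G_j}(\frac12)/\epsilon_j\to4>2^{3/2}$, contradicting \eqref{Eq_Contra}.
\end{proof}

\section{Persistence of translation invariance}

\begin{prop}
  \label{Prop_Persist}
  If the model $G$ of $(x_k,R_k)$ is $v$--invariant and $r_k\leq R_k$, then the model $G'$ of any subsequence of $(x_k,r_k)$ is $v$--invariant.
\end{prop}

\begin{proof}
  The number $\Theta:=\theta_G(0)$ is the density of a line.
  By Corollary~\ref{Cor_Lines} it takes only finitely many values, so we can argue by induction on $\Theta$.
  We can assume that $r_k=o(R_k)$, since otherwise $G'$ is a dilation of $G$.
  If $\Theta=0$, then $G'=0$ by \eqref{Eq_Compare}.

  Suppose that $\Theta>0$.
  Passing to a tangent model, we can decrease $R_k$, keeping $r_k=o(R_k)$, so that $G$ is a line of density $\Theta$.
  With $\eta$ as in Proposition~\ref{Prop_Liouville}, set
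  \[
    h_k(\rho):=\rho^{-3}\int_{Q_\rho}|w|^2|\rd u_{i_k}|^2(x_k+y)\,\rd y,\qquad
    s_k:=\min\{s\in[r_k,R_k]:h_k\leq\eta\text{ on }[s,R_k]\}.
  \]
  Since $h_k(\rho R_k)\to0$ locally uniformly in $\rho\in(0,\infty)$, $s_k$ is defined for $k\gg1$ and $s_k=o(R_k)$.
  Let $G''$ be the model of a subsequence of $(x_k,s_k)$.
  Then $h_{G''}(R)\leq\eta$ for $R\geq1$, and $\theta_{G''}\leq\Theta$ by \eqref{Eq_Compare}.

  By \eqref{Eq_Eps}, for every $\rho\in[s_k,R_k]$ the map $u_{i_k}$ satisfies $\rho^2|\rd u_{i_k}|^2\lesssim\eta+\rho^2$ on $x_k+\Sigma_{\rho/2}$.
  The class of the closed-up discs is therefore defined throughout this range of radii, and does not depend on $\rho$.
  So $G''$ has the same flux as $G$, namely $\Theta$.
  By Proposition~\ref{Prop_Liouville}, $G''$ is $v$--invariant; write $\gamma''=\rd t\otimes m$.

  If $s_k=r_k$ infinitely often, then $G'=G''$ and we are done.
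  Otherwise $h_k(s_k)=\eta$ for $k\gg1$, so $m$ is not concentrated at $0$.
  By \eqref{Eq_m}, $\theta_{G''}(0)<m(v^\perp)\leq\Theta$.
  The induction hypothesis, applied to $(x_k,s_k)$, shows that $G'$ is $v$--invariant.
\end{proof}

\section{Covering the blow-up locus by arcs}
\label{Sec_Arcs}

We first explain how points of $S$ are seen by the models.
Let $x_k\in S$ tend to $0$ and let $d_k\to0$ be positive.
By \eqref{Eq_Mono}, $\mu(B_{d_k}(x_k))\geq6\epsilon_1d_k$ for $k\gg1$.
So there are $n_k$ with $\mu_i(B_{d_k}(x_k))\geq4\epsilon_1d_k$ for all $i\geq n_k$.
Using \eqref{Eq_Mono} again, we find that the model $G$ of $(i_k,x_k,r_k)$ satisfies
\begin{equation}
  \label{Eq_Lower}
  \theta_G(0)\geq\epsilon_1\quad\text{whenever }i_k\geq n_k\text{ and }d_k=o(r_k).
\end{equation}

\begin{prop}
  \label{Prop_Rays}
  Let $x_k\in S\setminus\{0\}$ with $x_k\to0$ and $x_k/|x_k|\to v$.
  Let $n_k\in\N$ and $0<\delta_k=o(|x_k|)$ be given.
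  After passing to a subsequence, there are $i_k\geq n_k$ and $R_k$ with $\delta_k=o(R_k)$ such that the model of $(i_k,x_k,R_k)$ is a non-zero line of direction $v$.
  In particular, $v\in\fd_{x_0}$.
\end{prop}

\begin{proof}
  If the $i_k$ are large enough, then the trace of the model $G$ of $(i_k,0,|x_k|)$ is a limit of rescalings of $\mu$ about $x_0$.
  Since the density of $\mu$ at $x_0$ exists, $G$ is a cone.
  By \eqref{Eq_Lower}, we can also arrange that $\theta_G(v)\geq\epsilon_1$.
  The model of $(x_k,|x_k|)$ is the translate of $G$ which moves $v$ to $0$.
  Its tangent model at $0$ is the required line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_A}]
  We begin with the second bullet.
  At $\nu$--almost every $x_0$ the rescalings of $\mu$ converge to $\Theta(x_0)\,\cH^1\lfloor T_{x_0}\Gamma$, by Theorem~\ref{Thm_W}.
  This is the trace of a model $G$, which is a cone.
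  Since $G(y,y)=0$, it is a line with direction spanning $T_{x_0}\Gamma$, and Corollary~\ref{Cor_Lines} applies.

  Now let $x_0\in S$.
  For $v\in\fd_{x_0}$ use coordinates $(t,w)\in\R v\oplus v^\perp$ and set $\cC_v:=\{|w|<\kappa t\}$.
  We can assume that $\kappa$ is so small that these cones have closures meeting only in $0$.
  By Proposition~\ref{Prop_Rays}, they cover $S\cap B_\delta\setminus\{0\}$ for small $\delta$, and
  \begin{equation}
    \label{Eq_Thin}
    |w(x)|=o(t(x))\quad\text{as }x\to0\text{ in }S\cap\cC_v .
  \end{equation}
  Define a partial order on $\cC_v$ by
  \[
    x\preceq x'\quad:\Longleftrightarrow\quad|w(x')-w(x)|\leq\kappa\,(t(x')-t(x)),
  \]
  and set $N:=\lfloor\Lambda/\epsilon_1\rfloor$.

  \step1{For small $\delta$, every antichain in $S\cap\cC_v\cap B_\delta$ has at most $N$ elements.}

  Otherwise there are antichains $\{x_k^0,\dots,x_k^N\}\subset S\cap\cC_v$ tending to $0$.
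  For $a\neq b$ we have
  \begin{equation}
    \label{Eq_Anti}
    |w(x_k^a)-w(x_k^b)|>\kappa\,|t(x_k^a)-t(x_k^b)| .
  \end{equation}
  Together with \eqref{Eq_Thin} this shows that their diameters $\delta_k$ are $o(|x_k^0|)$.
  Let $d_k$ be $1/k$ times the least distance between two of the $x_k^a$.
  Choose $n_k$ so that \eqref{Eq_Lower} holds for all $N+1$ sequences, and then $i_k$ and $R_k$ by Proposition~\ref{Prop_Rays}.
  The sequences $(x_k^a,R_k)$ all have the same line as their model.
  By Proposition~\ref{Prop_Persist}, all models with centres $x_k^a$ and scales at most $R_k$ are $v$--invariant.

  We claim the following.
  Let $a\in A\subset\{0,\dots,N\}$, and let $r_k$ be the diameter of $\{x_k^b:b\in A\}$.
  If $\rho_k\leq R_k$ and $d_k+r_k=o(\rho_k)$, then the model $G$ of any subsequence of $(x_k^a,\rho_k)$ satisfies
  \[
    \theta_G(0)\geq\epsilon_1\#A .
  \]
  For $\#A=1$ this is \eqref{Eq_Lower}.
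  Suppose that $\#A\geq2$.
  Pass to a subsequence such that $(x_k^a,r_k)$ has a model, with trace $\rd t\otimes m$, and such that $(x_k^b-x_k^a)/r_k\to y^b$ for each $b\in A$.
  Partition $A$ according to the value of $y^b$.
  There are at least two parts, and by \eqref{Eq_Anti} different parts have different $w(y^b)$.
  By induction on $\#A$ and \eqref{Eq_m}, a part $A'$ contributes an atom of $m$ of mass at least $\epsilon_1\#A'$.
  Hence $m(v^\perp)\geq\epsilon_1\#A$.
  The claim now follows from \eqref{Eq_m} and \eqref{Eq_Compare}.

  Taking $A=\{0,\dots,N\}$ and $\rho_k=R_k$ gives $\Lambda\geq\epsilon_1(N+1)$, a contradiction.

  \step2{Construction of the arcs.}

  Dilworth's theorem \cite{Dil50} states that a partially ordered set, finite or not, in which every antichain has at most $N$ elements is a union of $N$ chains.
  A chain in $\cC_v\cap B_\delta$, together with $0$, is the graph of a $\kappa$--Lipschitz function on a subset of $[0,\delta]$.
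  Such a function extends to $[0,\delta]$ with the same constant.
  This proves the first bullet.
  Since $S$ is compact, finitely many of the balls $B_\delta(x_0)$ cover it.
\end{proof}

\section{Bubbling where the limit is smooth}
\label{Sec_Graph}

\begin{proof}[Proof of Theorem~\ref{Thm_B}]
  The set $\cB$ does not depend on $x_0$.
  So $\fd_x=\{v_\xi(x):\xi\in\Xi\}$ for a fixed finite set $\Xi\subset S^2$.
  Since $\sing(u)$ is disjoint from $M_{\rm reg}$, the sets $S$ and $\Gamma$ agree there.
  Let $x_0\in\Gamma\cap M_{\rm reg}$, $\xi\in\Xi$ and $v:=v_\xi(x_0)$.
  With the notation of Section~\ref{Sec_Arcs}, set $\cC:=\cC_v\cap\{t<\delta\}$ for a small $\delta>0$.

  \step1{For $\nu$--almost every $x\in\cC$, $T_x\Gamma$ is spanned by $v_\xi(x)$.}

  If this fails for every $\delta$, then there are $\xi'\in\Xi\setminus\{\pm\xi\}$ and points $x_k\to0$ in $\Gamma\cap\cC_v$ at which the rescalings of $\mu$ converge to a line measure of direction $v_{\xi'}(x_k)$ and density at least $\epsilon_1$.
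  Choose $r_k=o(|x_k|)$ small enough and then $n_k$ large enough.
  For $i_k\geq n_k$, every model of $(i_k,x_k,r_k)$ then has a non-zero trace supported on $\R v_{\xi'}(x_0)$.
  But by Propositions~\ref{Prop_Rays} and~\ref{Prop_Persist}, for suitable $i_k\geq n_k$ such a model is $v$--invariant.
  This is a contradiction.

  \step2{In $\cC$ the measure $\nu$ is invariant under the flow of $v_\xi$.}

  Set $\omega_\xi:=\sum\xi_a\omega_a$.
  The vector fields dual to $-2u_i^*\omega_\xi$ are divergence free.
  They subconverge to a vector-valued measure $W$ with $|W|\lesssim\mu+\cH^3$.
  Outside $S$, $W$ agrees with the vector field dual to $-2u^*\omega_\xi$, which is smooth and divergence free on $M_{\rm reg}$.
  The difference is thus a divergence free measure $Y\nu$ on $M_{\rm reg}$, with $Y$ bounded.
  Blow up at a Lebesgue point $x\in\cC$ of $Y$ at which $\mu$ has a tangent line as in Step 1.
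  By Proposition~\ref{Prop_Stress}, $Y(x)\gamma=Tv_\xi(x)=\gamma v_\xi(x)$.
  Hence $Y=v_\xi$ almost everywhere in $\cC$, and $\operatorname{div}(v_\xi\nu)=0$ there.

  \step3{We prove the theorem.}

  By Step 2, $\Gamma\cap\cC$ is a union of orbits of $v_\xi|_{\cC}$.
  Follow one of them backwards.
  Along it $t$ decreases at a rate close to one, and by \eqref{Eq_Thin} it cannot reach the lateral boundary of $\cC$.
  So it runs into $x_0$.
  Therefore $\nu\lfloor\cC$ is a constant multiple $\Theta_\xi\geq0$ of $\cH^1$ on the forward orbit of $x_0$.
  Near $x_0$, $\Gamma$ is the union of those half-orbits for which $\Theta_\xi>0$.

  The rescalings of $\mu$ about $x_0$ converge to $\gamma=\sum_\xi\Theta_\xi\,\cH^1\lfloor\R_+v_\xi(x_0)$.
  This is the trace of a cone, so $Ty=\gamma y$.
  Testing $\operatorname{div}T=0$ with $\psi(|y|)e_a$ for $a=1,2,3$ gives $\sum_\xi\Theta_\xi v_\xi(x_0)=0$.
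\end{proof}

\section{Prescribing the blow-up locus}

We now prove Theorem~\ref{Thm_C}.
The idea is to place a holomorphic sphere on each slice $\{t\}\times T^2$, at a scale $\lambda(t)$ which vanishes to infinite order on $K$.
We correct this map until it solves the Fueter equation to infinite order along $K\times\{0\}$.
The remaining error is smooth on $M$ and can be absorbed into a Hamiltonian.

Write points of $M$ as $(t,w)$, with $w=w_1+iw_2$ near $0\in T^2$.
Set $J:=-I_1$, so that
\[
  -I_2\fF u=\del_{w_1}u+J\del_{w_2}u+I_3\del_tu .
\]
Let $f\colon\C\cup\{\infty\}\to(X,J)$ be a holomorphic embedding, $p:=f(\infty)$ and $f_\lambda(w):=f(w/\lambda)$.
Its energy is $E$.
Since $|\rd f|^2=O(|z|^{-4})$, we can translate $z$ to achieve
\begin{equation}
  \label{Eq_Centre}
  \int_\C\bar z\,|\rd f|^2=0 .
\end{equation}
Choose a smooth function $d\colon S^1\to[0,1]$ with zero set $K$.
For $q=(\epsilon,s)\in[0,1]^2$ set
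\[
  \lambda(q,t):=\exp\Big(-\frac1{\epsilon d(t)+s}\Big),
\]
with $\lambda:=0$ where the denominator vanishes.
Each derivative of $\ell:=\log\lambda$ is bounded by a constant times a power of $|\ell|$.
So it is $O(\lambda^{-\delta})$ for every $\delta>0$.
Finally, embed $X$ isometrically into some $\R^n$.

\begin{prop}
  \label{Prop_Family}
  There is a map $u\colon[0,1]^2\times M\to X$ such that:
  \begin{enumerate}
  \item $u$ is smooth outside $\{\lambda=0,\ w=0\}$, and $u=p$ where $\lambda=0$.
  \item $\fF u$ extends to a smooth map $e\colon[0,1]^2\times M\to\R^n$ which vanishes where $\lambda=0$.
  \item Where $\lambda>0$, we have $|u(q,t,0)-f(0)|\lesssim\lambda^{1/2}$ and
  \[
    \int_{\{t\}\times T^2}\Big||\rd u|^2-\mathbf 1_{\{|w|\leq1\}}|\rd_wf_\lambda|^2\Big|\lesssim\lambda^{1/2}.
  \]
  Here $\rd u$ is the differential along $M$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Set $z:=w/\lambda$, $\jz:=(1+|z|^2)^{1/2}$ and $\sigma:=\lambda\jz=(\lambda^2+|w|^2)^{1/2}$.
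  We work on
  \[
    \cU:=\{(q,t,z):\lambda>0,\ |\lambda z|\leq1\},
  \]
  where $\sigma\leq\sqrt2$ and $\jz\leq\sqrt2/\lambda$.
  A function on $\cU$, or a section of a tensor bundle of $f^*TX$ over $\cU$, has \textbf{type} $(k,a)$ if it and all of its derivatives with respect to $\jz\nabla_{z_1}$, $\jz\nabla_{z_2}$, $\del_t$ and $\del_q$ are
  \[
    O\big(\lambda^{-\delta}\sigma^k\jz^{-a}\big)\quad\text{for every }\delta>0 .
  \]
  Types add under products, and type $(k,a)$ implies type $(k',a')$ for $k'\leq k$ and $a'\leq a$.
  Write $\del_j:=\del_{z_j}$, $Z:=z_1\del_1+z_2\del_2$ and $\ell':=\del_t\ell$.
  Then $\lambda$, $\ell'$, $\del_jf$ and $Zf$ have types $(1,1)$, $(0,0)$, $(0,2)$ and $(0,1)$ respectively.
  A section $\xi$ of type $(1,1)$ is $O(\lambda^{1-\delta})$, so any smooth function of $(f,\xi)$ has type $(0,0)$.

  \step1{The equation for $u=\exp_{f(z)}\xi$.}

  Let $\Pi$ be the parallel transport from $f$ to $u$ along the geodesic in direction $\xi$.
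  It commutes with the $I_a$.
  We have $\Pi^{-1}\rd u=A(\xi)\rd f+B(\xi)\nabla\xi$ for smooth maps $A,B\colon TX\to\operatorname{End}(TX)$.
  By the Jacobi equation, $A-1$ and $B-1$ vanish to second order at $\xi=0$.
  The $t$--derivative at fixed $w$ is $\del_t-\ell'Z$.
  Therefore $\cN(\xi):=-\lambda\Pi^{-1}I_2\fF u$ is given by
  \[
    \cN(\xi)=A\del_1f+B\nabla_1\xi+J(A\del_2f+B\nabla_2\xi)
    +\lambda I_3\big(B(\del_t\xi-\ell'\nabla_Z\xi)-\ell'AZf\big).
  \]
  In particular, $\cN(0)=-\lambda\ell'I_3Zf$.
  Set $D:=\nabla_1+J\nabla_2$.
  If $\xi$ has type $(1,1)$ and $\zeta$ has type $(k,1)$ with $k\geq1$, then
  \begin{equation}
    \label{Eq_Gain}
    \cN(\xi+\zeta)-\cN(\xi)-D\zeta\quad\text{has type }(k+1,2).
  \end{equation}
  Indeed, $A(\xi+\zeta)-A(\xi)$ and $B(\xi+\zeta)-B(\xi)$ have type $(k+1,2)$.
  So do $(B(\xi+\zeta)-1)\nabla_j\zeta$, $\lambda\del_t\zeta$ and $\lambda\ell'\nabla_Z\zeta$.
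  Every term in \eqref{Eq_Gain} is one of these times a factor of type $(0,0)$.

  \step2{A holomorphic frame.}

  The normal bundle of $f$ is $\mathcal O(-2)$, and $H^1(\mathbf P^1,\mathcal O(4))=0$.
  Hence $f^*TX\cong\mathcal O(2)\oplus\mathcal O(-2)$, with the first summand tangent to the curve.
  So over $\C$ there is a holomorphic frame $e_1=\del_1f$, $e_2$ such that $z^2e_1$, $z^{-2}e_2$ extends to a frame at $\infty$.
  We use the symbols and the operators $P_n$ of Appendix~\ref{App}.
  A section $r=r^1e_1+r^2e_2$ is a symbol of order $\alpha$ if and only if $r^1$ and $r^2$ have orders $\alpha+2$ and $\alpha-2$.
  Moreover,
  \[
    D(r^1e_1+r^2e_2)=2(\del_{\bar z}r^1)e_1+2(\del_{\bar z}r^2)e_2 .
  \]

  \step3{There is a $\xi_1$ of type $(1,1)$ such that $\cN(\xi_1)$ has type $(2,2)$.}

  The section $r:=I_3Zf=\bar z\,I_3e_1$ has order $-1$.
  The form $\Omega:=\omega_2-i\omega_3$ is holomorphic symplectic for $J$.
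  The holomorphic function $\Omega(e_1,e_2)$ is bounded, hence a non-zero constant.
  So $r^2$ is a constant multiple of $\Omega(e_1,r)=-i\bar z|e_1|^2$, and $\int r^2=0$ by \eqref{Eq_Centre}.
  By Proposition~\ref{Prop_Dbar},
  \[
    \zeta:=\tfrac12\big((P_3r^1)e_1+(P_0r^2)e_2\big)
  \]
  solves $D\zeta=r$ and has order $\delta$ for every $\delta>0$.
  Since $\jz\lesssim\lambda^{-1}$ on $\cU$, $\xi_1:=\lambda\ell'\zeta$ has type $(1,1)$.
  As $\cN(0)+D\xi_1=0$, the assertion follows from \eqref{Eq_Gain}.

  \step4{For $k\geq2$ there are $\xi_k$ of type $(k,1)$ such that $\cN(\xi_1+\dots+\xi_k)$ has type $(k+1,2)$.}

  By induction, $\cN_k:=\cN(\xi_1+\dots+\xi_{k-1})$ has type $(k,2)$.
  Extend $r:=-\psi(|w|)\cN_k$ by zero to all $z\in\C$, and set
  \[
    \xi_k:=\tfrac12\big((P_{k+2}r^1)e_1+(P_{k-2}r^2)e_2\big).
  \]
  For every $\delta\in(0,1)$, the symbol seminorms of order $k-2+\delta$ of $r$ and of its $(q,t)$--derivatives are $O(\lambda^{k-\delta})$.
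  The $P_n$ commute with these derivatives.
  By Proposition~\ref{Prop_Dbar}, the same bound holds for the seminorms of order $k-1+\delta$ of $\xi_k$ and its $(q,t)$--derivatives.
  Since $\lambda^{k-\delta}\jz^{k-1+\delta}\lesssim\lambda^{-2\delta}\sigma^k\jz^{-1}$ on $\cU$, $\xi_k$ has type $(k,1)$.
  The section $\cN_k+D\xi_k=(1-\psi(|w|))\cN_k$ is supported where $\sigma\geq\frac12$, so it has type $(k+1,2)$.
  Now apply \eqref{Eq_Gain}.

  \step5{There is a $\xi$ of type $(1,1)$, vanishing for $\sigma\geq\frac12$, such that $\cN(\xi)$ has type $(k,2)$ for all $k$.}

  This is Borel summation.
  Each type is defined by countably many seminorms.
  The functions $\psi(\sigma/\tau)$ have type $(0,0)$ uniformly in $\tau\in(0,\frac12]$, and $\sigma\leq\tau$ on their supports.
  Hence $\psi(\sigma/\tau)\xi_k\to0$ in type $(k-1,1)$ as $\tau\to0$.
  Choose $\tau_k\to0$ in $(0,\frac12]$ such that the first $k$ seminorms of type $(k-1,1)$ of $\psi(\sigma/\tau_k)\xi_k$ are at most $2^{-k}$, and set
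  \[
    \xi:=\sum_{k\geq1}\psi(\sigma/\tau_k)\,\xi_k .
  \]
  Each $(1-\psi(\sigma/\tau_j))\xi_j$ has type $(k,1)$ for all $k$.
  So $\xi-(\xi_1+\dots+\xi_k)$ has type $(k+1,1)$.
  Since $D$ maps type $(k+1,1)$ to type $(k+1,2)$, \eqref{Eq_Gain} and Step 4 show that $\cN(\xi)$ has type $(k+1,2)$.

  \step6{We prove the proposition.}

  Set $u:=p$ where $\lambda=0$ or $|w|\geq1$.
  Elsewhere set
  \[
    u:=\begin{cases}
      \exp_{f(z)}\xi&\text{if }|w|\leq\frac12,\\
      f\big(w/(\lambda\psi(|w|))\big)&\text{if }\frac12\leq|w|\leq1 .
    \end{cases}
  \]
  This is smooth where $\lambda>0$.
  For $|w|\geq\frac12$, $u$ is a smooth function of $\lambda\psi(|w|)/w$.
  So all derivatives of $u-p$, and of $\fF u$, are $O(\lambda^{1-\delta})$ there.

  For $|w|\leq\frac12$ we regard all quantities as $\R^n$--valued.
  Derivatives in $(q,t)$ at fixed $w$ preserve types, and derivatives in $w$ map type $(k,a)$ to type $(k-1,a)$.
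  The error $\fF u=\lambda^{-1}I_2\Pi\cN(\xi)$ has type $(k,1)$ for all $k$.
  So all of its derivatives in $(q,t,w)$ have type $(1,1)$ and are $O(\lambda^{1/2})$.
  Since $\lambda$ vanishes to infinite order on its zero set, $\fF u$ extends smoothly by zero.
  This proves (2).
  Similarly, $u-p$ has type $(0,1)$, so all of its derivatives are $O(\lambda^{1/2})$ locally uniformly in $w\neq0$.
  This proves (1).

  Finally, $u-f_\lambda$ has type $(1,1)$, which gives the first part of (3).
  On $\{|w|\leq1\}$ we have
  \[
    |\del_tu|+|\rd_w(u-f_\lambda)|\lesssim\lambda^{1-\delta}\sigma^{-1}
    \quad\text{and}\quad
    |\rd_wf_\lambda|\lesssim\lambda\sigma^{-2}.
  \]
  The integral in (3) is thus at most a constant times $\int_{|w|\leq1}(\lambda^{2-\delta}\sigma^{-3}+\lambda^{2-2\delta}\sigma^{-2})\lesssim\lambda^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_C}]
  Define $H_q(x,y):=\inner{e(q,x)}{y}_{\R^n}$ for $x\in M$ and $y\in X$.
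  It depends smoothly on $q$, and $H_0=0$.
  Its gradient along $X$ is the tangential part of $e(q,x)$.
  At $y=u(q,x)$ the vector $e(q,x)$ is tangent to $X$.
  So, for $s>0$, the smooth map $u_q:=u(q,\cdot)$ solves $\fF u_q=\nabla H_q(u_q)$.
  Its energy is bounded uniformly in $q$ by Proposition~\ref{Prop_Family}(3).
  Fix a small $\epsilon>0$ and a null-sequence $s_i\in(0,\epsilon]$, and set
  \[
    u_i:=u_{(\epsilon,s_i)},\qquad H_i:=H_{(\epsilon,s_i)},\qquad u:=u_{(\epsilon,0)},\qquad H:=H_{(\epsilon,0)} .
  \]

  By Proposition~\ref{Prop_Family}(1), $u_i\to u$ in $C^\infty_{\rm loc}$ outside $K\times\{0\}$.
  For $t\in K$ we have $u_i(t,0)\to f(0)\neq p$, whereas $u_i(t,w)\to p$ for $w\neq0$.
  Hence $S=K\times\{0\}$.
  The restriction of $|\rd u_i|^2$ to the slice $\{t\}\times T^2$ converges, as a measure, to that of $|\rd u|^2$ if $t\notin K$, and to $E\delta_0$ if $t\in K$.
  Dominated convergence gives $\nu=E\,\cH^1\lfloor S$.

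  Let $t_0\in K$.
  For $|t-t_0|\leq r$ we have $\lambda(\epsilon,0,t)=O(r^4)$, and $\rd u=0$ on the slices over $K$.
  By Proposition~\ref{Prop_Family}(3),
  \[
    \int_{B_r(t_0,0)}|\rd u|^2=E\,\cH^1\big((t_0-r,t_0+r)\setminus K\big)+o(r).
  \]
  This identifies $\sing(u)$.
  If $t_0\in\del K$, then $u(t,0)\to f(0)$ as $t\to t_0$ in $S^1\setminus K$, whereas $u(t_0,w)=p$ for $w\neq0$.
  So $u$ has no continuous extension to $(t_0,0)$.

  It remains to make the Hamiltonian independent of $i$.
  Choose a $C^\infty$--small function $s\colon T^4\to[0,\epsilon]$ with a convergent sequence of critical points $c_i$ whose values $s_i:=s(c_i)$ are positive and tend to zero.
  A sum of bump functions with disjoint supports and rapidly decreasing heights will do.
  On $M\times X\times T^4$ set
  \[
    \hat H(x,y,c):=H_{(\epsilon,s(c))}(x,y).
  \]
  Its gradient along $T^4$ vanishes at each $c_i$.
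  Therefore the maps $\hat u_i:=(u_i,c_i)$ solve $\fF\hat u_i=\nabla\hat H(\hat u_i)$, and they have all the asserted properties.
\end{proof}

\appendix
\section{The Cauchy--Riemann operator on symbols}
\label{App}

A smooth function $g$ on $\C$ is a \textbf{symbol of order} $\alpha$ if the seminorms $\sup\jz^{j-\alpha}|\nabla^jg|$ are finite for all $j\geq0$.
The same definition applies to sections of $f^*TX$.
For $n\in\N_0$ set
\[
  P_ng(z):=\frac1\pi\int_\C\frac{g(\zeta)}{z-\zeta}\Big(\psi(|\zeta|)+(1-\psi(|\zeta|))\frac{z^n}{\zeta^n}\Big)\,\rd^2\zeta .
\]

\begin{prop}
  \label{Prop_Dbar}
  If $n-2<\alpha<n-1$, then $P_n$ maps symbols of order $\alpha$ continuously to symbols of order $\alpha+1$, and $\del_{\bar z}P_ng=g$.
  If $g$ has order $-3$ and $\int g=0$, then $P_0g$ has order $-2+\delta$ for every $\delta>0$.
\end{prop}

\begin{proof}
  The integral converges because $\alpha<n-1$, and $P_ng$ is locally bounded.
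  The bracket is holomorphic in $z$ and equals $1$ for $z=\zeta$, so $\del_{\bar z}P_ng=g$.
  For $|z|\geq4$, split the domain at $|\zeta|=1$, $|z|/2$ and $2|z|$.
  The disc $|\zeta|\leq1$ contributes $O(|z|^{-1}+|z|^{n-1})$.
  The other three parts are bounded by multiples of
  \[
    |z|^{n-1}\int_1^{|z|}\rho^{\alpha-n+1}\,\rd\rho,\qquad
    |z|^{\alpha+1},\qquad
    |z|^n\int_{|z|}^\infty\rho^{\alpha-n}\,\rd\rho .
  \]
  All of these are $O(|z|^{\alpha+1})$.
  Interior estimates for $\del_{\bar z}$ on discs of radius $\jz/2$ bound the derivatives.
  If $\int g=0$, then $z\,P_0g=P_0(zg)$, and $zg$ has order $-2+\delta$.
  So the last assertion follows from the first.
\end{proof}

\end{document}
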